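\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\centerline{{\bf Davie's uniqueness theorem for distributional drifts}}

\vskip .2in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{{\bf Abstract}}
\vskip .1in

We study the equation $dX_t=b(X_t)\,dt+dW_t$ along individual Brownian paths when $b$ is a distribution. For isotropic Gaussian drifts of sufficiently small negative regularity, we prove that Davie's uniqueness theorem holds if and only if the compressibility exceeds $d/4$. In particular, it holds for gradient fields in dimensions two and three, although the solutions coalesce. For rougher drifts of the same family there is a range in which the equation has a unique strong solution, while almost every path admits a continuum of solutions. For an arbitrary periodic drift of regularity $-s>-1/3$, all solutions issued from one point lie within a distance of order $t^{1/(2s)}$ from each other at time $t$.

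AMS Subject Classification: 60H10, 60H50, 60K37.

Keywords: Brownian motion, path-by-path uniqueness, distributional drift, Kraichnan model

\vskip .2in

\section{Introduction}

Let $W$ be a standard Brownian motion in $\R^d$. We are concerned with the equation
\begin{equation}\label{main}
X_t=x+W_t+\int_0^t b(X_s)\,ds
\end{equation}
when the trajectory of $W$ is frozen and solutions need not be adapted. Davie \cite{D} showed that for a bounded Borel drift, possibly depending on time, almost every trajectory admits exactly one solution. Shaposhnikov \cite{S} derived this from the H\"older continuity of the stochastic flow. Anzeletti, L\^e and Ling \cite{ALL} carried his approach to the Krylov--R\"ockner class, with an exceptional set independent of $x$. In these results the drift is a function.

If $b$ is a distribution of regularity $-s>-1/2$, then \eqref{main} still has a weak solution, which is unique in law \cite{FIR,ZZ} and is strong for $d=1$ \cite{BC}. In the plane, Hess-Childs and Rowan \cite{HR} constructed, for each $s\in(0,1/2)$, a time-dependent drift of regularity $-s$ for which even pathwise uniqueness fails. Thus Davie's theorem does not extend to a whole space of negative regularity, and one has to ask for which distributions it survives. We address this question for isotropic Gaussian fields.

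Denote by $\cC^\beta$ the Besov space $B^\beta_{\infty,\infty}$ of $2\pi$-periodic distributions on $\R^d$. Put $P_t=e^{t\Delta/2}$ and $b_n=P_{4^{-n}}b$. Given a continuous path $w$ with $w_0=0$, we call $Y$ a \emph{path solution} on $[0,T]$ if $Y-w$ is H\"older continuous of some order greater than $3/4$ and
$$
Y_t=Y_0+w_t+\lim_{n\to\infty}\int_0^t b_n(Y_s)\,ds,\qquad t\le T .
$$
For continuous $b$ this is the usual notion. For distributions it is in essence the nonlinear Young solution of Catellier and Gubinelli \cite{CG}.

Let $d\ge2$ and $0\le\wp\le1$. For $k\ne0$ put $\hat k=k/|k|$ and
$$
Q(k)=\wp\,\hat k\otimes\hat k+\frac{1-\wp}{d-1}\,(I-\hat k\otimes\hat k).
$$
Consider the random field
\begin{equation}\label{field}
b(x)=\sum_{k\in\mathbb Z^d\setminus\{0\}}|k|^{1-H-d/2}\,Q(k)^{1/2}\xi_k\,e^{ik\cdot x},
\end{equation}
where the $\xi_k$ are standard complex Gaussian vectors, independent of $W$ and of each other except for the relation $\xi_{-k}=\overline{\xi_k}$. It belongs to $\cC^{\beta-1}$ for all $\beta<H$, and for $H<1$ it is not a function. The parameter $\wp$ is the compressibility. For $\wp=0$ the field is divergence free. For $\wp=1$ it is the gradient of a periodic fractional Brownian potential with Hurst index $H$.

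\begin{theorem}\label{th:main}
Let $2/3<H<1$. The following assertions hold for almost every field \eqref{field} and every $x\in\R^d$.
\begin{enumerate}[{1.}]
\item Let $4\wp>d$. There is $H_2=H_2(d,\wp)<1$ such that, if $H>H_2$, then for almost every Brownian path the equation \eqref{main} has exactly one path solution on each interval $[0,T]$. The exceptional set cannot be chosen independently of $x$.
\item Let $4\wp>d$ and $H_0=\sqrt{d/(4\wp)}$. There is $H_1=H_1(d,\wp)>H_0$ such that, if $H<H_1$, then for almost every Brownian path the equation \eqref{main} has a continuum of path solutions on each interval $[0,T]$. Nevertheless, for all $H>H_0$ it has a pathwise unique strong solution.
\item If $4\wp\le d$, then the nonuniqueness in assertion 2 occurs for all $H$.
\end{enumerate}
\end{theorem}

For example, Brownian motion in a fractional potential with $H$ close to one satisfies Davie's theorem exactly when $d\le3$. To our knowledge, assertion 1 is the first theorem of Davie's type for Brownian noise and a genuinely multidimensional distributional drift. Pathwise and path-by-path uniqueness were separated in \cite{SW,A} by specially designed drifts. Assertion 2 separates them for typical drifts in an open range of parameters. We do not compute $H_1$ or $H_2$, and we do not know whether they can be taken equal.

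The proof uses only a deterministic property of $b$, which is preserved when a smoother drift is added, for instance any bounded periodic one. We also obtain two results for arbitrary $b\in\cC^{-s}$ with $0<s<1/3$. On the line, Davie's theorem always holds (Theorem \ref{th:line}). In any dimension, the path solutions from one point lie within a distance of order $t^{1/(2s)}$ from each other at time $t$ (Theorem \ref{th:all}).

The argument of \cite{S} is not available here, because solutions coalesce and there is no flow of homeomorphisms. We follow instead the \emph{funnel}, that is, the set of points reached by all path solutions. An induction over time scales bounds its diameter by means of estimates for adapted solutions. As in \cite{S}, the starting point is a local error of order greater than one. For $H$ close to one, the funnel is moved by an almost linear map, which contracts on average. On the other hand, the funnel is connected, so it spreads strictly faster than a pair of solutions. This produces the gap between $H_0$ and $H_1$.

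At small scales, the differences of adapted solutions behave as in the Kraichnan model. The value $H_0$ is the threshold found for that model by Gaw\c{e}dzki and Vergassola \cite{GV} and by Le Jan and Raimond \cite{LR}. The inequality $4\wp>d$ is the condition for a smooth isotropic flow to have a negative top Lyapunov exponent \cite{LJ,BH}. We pass to the Kraichnan model by the classical method of perturbed test functions; compare \cite{Fa}. The idea of switching to a better point of a connected set comes from Cranston, Scheutzow and Steinsaltz \cite{CSS}. Uniqueness thresholds for random H\"older velocity fields are studied in \cite{CHR}.

\section{Auxiliary results}

From now on $2/3<H<1$ and $b\in\cC^{\beta-1}$ for every $\beta<H$. We put
$$
\nu=2-2H,\qquad \zeta=\nu/200,
$$
and fix $\alpha\in(2/3,H)$ with $H-\alpha\le\zeta/100$. We also fix an even integer $p\ge100d$; for Theorem \ref{th:main} we take $p=100d$. Constants denoted by $C$ may depend on $b$. Constants denoted by $L$ depend only on $d$ and $p$. The norm of $\cC^\beta$ is $\|\cdot\|_\beta$, the H\"older seminorm in time is $[\,\cdot\,]_\beta$, and $\delta_hf(x)=f(x+h)-f(x)$.

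We begin with the standard construction of weak solutions. Let $R^0_\lambda=(\lambda-\Delta/2)^{-1}$.

\begin{lemma}\label{le:res}
There is $\lambda_0\ge1$, depending only on $d$, $\alpha$ and a bound for $\|b\|_{\alpha-1}$, such that for $\lambda\ge\lambda_0$ and $f\in\cC^{\alpha-1}$ the equation
$$\lambda v-\tfrac12\Delta v-b\cdot\nabla v=f$$
has a unique solution $v=R_\lambda f$ in $\cC^{1+\alpha}$. Moreover, $\|\nabla R_\lambda b\|_\infty\le1/2$ and
\begin{gather}
\lambda^{\frac{1+\alpha}2}\|v\|_\infty+\lambda^{\frac12}\|v\|_\alpha+\lambda^{\frac\alpha2}\|\nabla v\|_\infty+\|\nabla v\|_\alpha\le C\|f\|_{\alpha-1},\label{res1}\\
\|\nabla v-\nabla R_\lambda^0f\|_\alpha\le C\lambda^{-1/12}\|f\|_{\alpha-1}.\label{res2}
\end{gather}
If $b\in\cC^{H-1}$, the same holds for large $\lambda$ with $H$ in place of $\alpha$.
\end{lemma}

\begin{proof}
On the $j$-th Littlewood--Paley block, $R^0_\lambda$ has norm at most $C\min(\lambda^{-1},4^{-j})$. This gives \eqref{res1} for $R^0_\lambda$, as well as $\|\nabla R^0_\lambda f\|_{1/2}\le C\lambda^{-1/12}\|f\|_{\alpha-1}$. Since $\alpha>1/2$, multiplication is continuous from $\cC^{\alpha-1}\times\cC^{1/2}$ to $\cC^{\alpha-1}$ (see \cite[Chapter 2]{BCD}). Hence $b\cdot\nabla R^0_\lambda$ has norm at most $C\lambda^{-1/12}$ on $\cC^{\alpha-1}$, and we set $R_\lambda=R^0_\lambda(1-b\cdot\nabla R^0_\lambda)^{-1}$.
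\end{proof}

Following \cite{FIR}, a continuous adapted process $X$ is called a \emph{weak solution} if, for $\lambda=\lambda_0$ and $u=R_\lambda b$,
\begin{equation}\label{zv}
d\bigl(X_t+u(X_t)\bigr)=\lambda u(X_t)\,dt+\bigl(I+\nabla u(X_t)\bigr)\,dW_t .
\end{equation}
Strong solutions and pathwise uniqueness refer to this equation. Initial points are always deterministic. In the coordinate $x+u(x)$ the coefficients of \eqref{zv} are bounded and continuous. By Skorokhod's existence theorem, for any finite set of initial points there are weak solutions from these points driven by one Brownian motion. Whenever several weak solutions appear together, they are driven by the same Brownian motion in the same filtration.

\begin{lemma}\label{le:ito}
Let $X$ be a weak solution and $\lambda\ge\lambda_0$. Then \eqref{zv} holds for this $\lambda$. If $f$ is periodic and H\"older continuous and $v=R_\lambda f$, then
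\begin{equation}\label{ito}
dv(X_t)=(\lambda v-f)(X_t)\,dt+\nabla v(X_t)\,dW_t .
\end{equation}
Almost surely, $X$ is a path solution.
\end{lemma}

\begin{proof}
Let $\Phi=\mathrm{id}+R_{\lambda_0}b$. Let $\Phi_n$ and $v_n$ be the analogues of $\Phi$ and $v$ for the drift $b_n$. By \eqref{res1} and uniqueness, $\Phi_n-\Phi$ and $v_n-v$ tend to zero in $C^1$. The function $g_n=v_n\circ\Phi_n^{-1}$ solves
$$
\lambda g_n-\tfrac12\bigl(\nabla\Phi_n\nabla\Phi_n^T\bigr)\circ\Phi_n^{-1}:\nabla^2g_n-\lambda_0(\mathrm{id}-\Phi_n^{-1})\cdot\nabla g_n=f\circ\Phi_n^{-1}.
$$
These equations are uniformly elliptic, with uniformly H\"older data. By the Schauder estimates, $g=v\circ\Phi^{-1}$ is of class $C^2$ and solves the limiting equation. It\^o's formula for $g(\Phi(X))$ gives \eqref{ito}.

Now apply \eqref{ito} to $f=b_n$. Since $\|b_n-b\|_{\alpha-1}\to0$ geometrically, the integrals $\int_0^tb_n(X_s)\,ds$ converge almost surely and locally uniformly to
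$$
\psi_t=u(X_0)-u(X_t)+\lambda\int_0^tu(X_s)\,ds+\int_0^t\nabla u(X_s)\,dW_s,\qquad u=R_\lambda b .
$$
Taking $\lambda=\lambda_0$ we find $X=X_0+W+\psi$, and then \eqref{zv} follows for every $\lambda$. Taking $\lambda=\max(\lambda_0,|t-s|^{-1})$ we obtain $\|\psi_t-\psi_s\|_{L^m}\le C_m|t-s|^{(1+\alpha)/2}$ for $|t-s|\le1$ and all $m$. By Kolmogorov's criterion, $\psi$ is H\"older of order $5/6$.
\end{proof}

We turn to path solutions. For a smooth periodic $f$ put $A^f_{s,t}(y)=\int_s^tf(y+w_u)\,du$. Let $\Xi_T(f)$ be the least constant such that, for $0\le s\le t\le T$ and all $y,y'$,
\begin{gather*}
|A^f_{s,t}(y)|\le\Xi_T(f)|t-s|^{5/6},\\
|A^f_{s,t}(y)-A^f_{s,t}(y')|\le\Xi_T(f)|t-s|^{1/2}|y-y'|^{2/3}.
\end{gather*}
Put $\Xi_T=\Xi_T(b_0)+\sum_n\Xi_T(b_{n+1}-b_n)$, and call $w$ \emph{good} if $\Xi_T<\infty$ for all $T$. For a good path the limit $A=\lim A^{b_n}$ exists and satisfies the same bounds with the constant $\Xi_T$. The last assertion of the next lemma is a version of Kneser's theorem.

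\begin{lemma}\label{le:path}
For Brownian motion, $\Xi_T$ has finite moments of all orders. If $w$ is good and $Y=w+\psi$ is a path solution on $[0,T]$, then
\begin{equation}\label{young}
\begin{gathered}
{}[\psi]_{5/6}\le C_T(1+\Xi_T)^3,\\
|\psi_t-\psi_s-A_{s,t}(\psi_s)|\le C_T(1+\Xi_T)^3|t-s|^{19/18}.
\end{gathered}
\end{equation}
Uniform limits of path solutions are path solutions. The path solutions starting in a nonempty compact set $K$ form a nonempty compact subset of $C([0,T],\R^d)$, which is connected if $K$ is connected.
\end{lemma}

\begin{proof}
Let $0<t-s\le1$. Express $A^f_{s,t}(y)$ by It\^o's formula for $(R^0_\lambda f)(y+W)$ with $\lambda=(t-s)^{-1}$. By \eqref{res1} for $R_\lambda^0$,
\begin{gather*}
\|A^f_{s,t}(y)\|_{L^m}\le C_m\|f\|_{\alpha-1}|t-s|^{(1+\alpha)/2},\\
\|A^f_{s,t}(y)-A^f_{s,t}(y')\|_{L^m}\le C_m\|f\|_{\alpha-1}|t-s|^{1/2}|y-y'|^\alpha .
\end{gather*}
Since $\alpha>2/3$, interpolation bounds the second quantity with exponents strictly greater than $1/2$ and $2/3$. The two-parameter Kolmogorov criterion gives $\|\Xi_T(f)\|_{L^m}\le C_{m,T}\|f\|_{\alpha-1}$. The first assertion follows.

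Let $w$ be good and $\psi\in C^\beta$ with $3/4<\beta\le5/6$. The sewing lemma \cite[Lemma 4.2]{FH}, applied to $A^f_{s,t}(\psi_s)$, yields
$$
\Bigl|\int_s^tf(w_u+\psi_u)\,du-A^f_{s,t}(\psi_s)\Bigr|\le C\,\Xi_T(f)[\psi]_\beta^{2/3}|t-s|^{1/2+2\beta/3}.
$$
Hence $I_n(\psi)=\int_0^\cdot b_n(w_u+\psi_u)\,du$ converges in $C^{5/6}$ to a limit $I(\psi)$, uniformly on bounded subsets of $C^\beta$. On such subsets $I$ is therefore continuous for the uniform norm. Path solutions correspond to solutions of $\psi=\psi_0+I(\psi)$. These belong to $C^{5/6}$ and satisfy $[\psi]_{5/6}\le\Xi_T+C_T\Xi_T[\psi]_{5/6}^{2/3}$. This proves \eqref{young}, closedness and compactness.

Let $\mathcal Y$ be the set of solutions $\psi$ with $\psi_0\in K$. Let $\mathcal Y_n$ be the set of solutions of
$$\psi=y+I_n(\psi)+g,\qquad y\in K,\quad g_0=0,\quad [g]_{5/6}\le\eps_n.$$
The sets $\mathcal Y_n$ are nonempty. They are connected if $K$ is, because $b_n$ is Lipschitz. If $\eps_n\to0$ slowly enough, they contain $\mathcal Y$. The a priori bound above shows that they are uniformly bounded in $C^{5/6}$, and every limit point of a sequence $\psi^n\in\mathcal Y_n$ lies in $\mathcal Y$. Thus $\mathcal Y$ is nonempty and is the Hausdorff limit of $\mathcal Y_n$. The lemma follows.
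\end{proof}

Define the funnel
$$
\cK_t(K)=\cK_t(K;w)=\{Y_t:\ Y\text{ is a path solution on }[0,t],\ Y_0\in K\},
$$
and write $\cK_t(x)$ if $K=\{x\}$. Path solutions can be restricted and concatenated, so
\begin{equation}\label{semi}
\cK_{s+t}(K;w)=\cK_t\bigl(\cK_s(K;w);\,w_{s+\cdot}-w_s\bigr).
\end{equation}
The relation ``$Y$ is a path solution for $w$'' is Borel. A Borel set with compact sections defines a Borel map into the space of compact sets and admits a Borel selection \cite[Theorem 28.8]{K}. Hence, on good paths, $\cK_t(K;w)$ is Borel in $(t,K,w)$. It depends only on $w|_{[0,t]}$, so we may combine \eqref{semi} with the strong Markov property of $W$. Note that the funnel is a function of $W$ alone. We may therefore estimate its law on any probability space carrying convenient weak solutions.

\vskip .1in
We now isolate the property of the field \eqref{field} that will be used. Put $\ell=(1+2H\wp)/(2H+d)$ and
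\begin{gather*}
D(h)=|h|^{2H}\Bigl(\ell\,\hat h\otimes\hat h+\frac{1-\ell}{d-1}(I-\hat h\otimes\hat h)\Bigr),\\
D(h,h')=\tfrac12\bigl(D(h)+D(h')-D(h-h')\bigr).
\end{gather*}
For some $c>0$ we have
\begin{equation}\label{spec}
D(h,h')=c\int_{\R^d}(e^{ik\cdot h}-1)(e^{-ik\cdot h'}-1)\,Q(k)\,|k|^{-2H-d}\,dk .
\end{equation}
For $h=h'$ this follows from homogeneity, rotation invariance and the identity
$$\int_{S^{d-1}}|\omega_1|^{2H+2}d\omega=\frac{2H+1}{2H+d}\int_{S^{d-1}}|\omega_1|^{2H}d\omega.$$
The general case follows by polarization, since the integral is real.

Let $G=\nabla(-\Delta/2)^{-1}(b-\bar b)$, where $\bar b$ is the mean of $b$. This is a matrix field in $\cC^\alpha$. We say that $b$ is \emph{of type $(H,\wp)$} if there are $\kappa,\eta_0,C>0$ such that
\begin{equation}\label{type}
\bigl\|P_r\bigl[\delta_hG\,(\delta_{h'}G)^T\bigr]-\kappa D(h,h')\bigr\|_\infty\le Cr^{2H+\eta_0},\qquad |h|,|h'|\le r\le1 .
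\end{equation}
The type is unchanged if $b$ is replaced by $-b$, or if an element of $\cC^{\beta-1}$ with $\beta>H$ is added to $b$. We shall prove Theorem \ref{th:main} for every drift of type $(H,\wp)$.

\begin{lemma}\label{le:gauss}
The field \eqref{field} is almost surely of type $(H,\wp)$.
\end{lemma}

\begin{proof}
The $j$-th Littlewood--Paley block of $b$ has variance of order $2^{j\nu}$, which gives the required regularity. Denote by $M(x,h,h',r)$ the random matrix $P_r[\delta_hG(\delta_{h'}G)^T](x)$. Its mean is
$$4\sum_{k\neq 0}(e^{ik\cdot h}-1)(e^{-ik\cdot h'}-1)Q(k)|k|^{-2H-d}.$$
The summand is $O(r^2|k|^{\nu-d})$, and its gradient in $k$ is $O(r^2|k|^{\nu-d-1})$. Since $0<\nu<1$, the sum differs from the integral by $O(r^2)$. By \eqref{spec}, $\E M=\kappa D(h,h')+O(r^{2H+\nu})$ for some $\kappa>0$.

Put $c_k=\min(1,r^2|k|^2)|k|^{-2H-d}$. The entries of $M-\E M$ lie in the second Wiener chaos, and their variance is at most
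$$
C\sum_{j,k}c_jc_ke^{-r|j+k|^2}\le Cr^{2H}\sup_j\sum_{k}r^2|k|^{\nu-d}e^{-r|j+k|^2}\le Cr^{4H+\nu/2}.
$$
For the last step, split the sum at $|k|=r^{-1/2}$. By hypercontractivity, $\|M-\E M\|_{L^m}\le C_mr^{2H+\nu/4}$ for all $m$. For $2^{-n-1}\le r\le2^{-n}$, take a $2^{-10n}$-net in the variables $(x,h,h',r)$. The Borel--Cantelli lemma gives \eqref{type} on these nets with $\eta_0=\nu/8$. The H\"older continuity of $G$ extends it to all points.
\end{proof}

For the rest of this section $b$ is of type $(H,\wp)$. For $n\in\{1,2\}$ and $h=(h_1,\dots,h_n)\in\R^{nd}$ let
$$
\cA=\frac12\sum_{i,j=1}^nD(h_i,h_j):\nabla_{h_i}\nabla_{h_j}.
$$
For $n=1$ a direct computation gives
\begin{equation}\label{power}
\cA|h|^\gamma=\frac{\ell\gamma}2(\gamma-\gamma_0)|h|^{\gamma-\nu},\qquad\gamma_0=2-\frac1\ell .
\end{equation}
The difference $\gamma_0-\nu$ has the same sign as $4H^2\wp-d$.

\begin{proposition}\label{pr:avg}
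There are $\eta\in(0,1)$ and $r_0,C>0$ with the following property. Let $X^0,\dots,X^n$ be weak solutions and $Z=(X^1-X^0,\dots,X^n-X^0)$. Let $r\le r_0$, and let $\varphi\in C^3(\R^{nd})$ be supported in $\{|h|\le r\}$, with $|\nabla^j\varphi|\le r^{-j}$ for $0\le j\le3$. Let $S$ be the $r/8$-neighbourhood of its support. Then there are adapted processes $\xi$ and $e$ such that
$$
|\xi_t|\le Cr^\eta 1_S(Z_t),\qquad|e_t|\le Cr^{\eta-\nu}1_S(Z_t),
$$
and $\varphi(Z_t)+\xi_t-\int_0^t\bigl(\kappa\cA\varphi(Z_s)+e_s\bigr)\,ds$ is a continuous martingale.
\end{proposition}

\begin{proof}
Write $X=X^0$. Let $a(x,h)$ be the matrix with blocks $\delta_{h_i}G(x)\,(\delta_{h_j}G(x))^T$. For $|h|,|h'|\le3r$,
\begin{equation}\label{abound}
|a(x,h)|\le Cr^{2\alpha},\qquad|a(x,h)-a(x,h')|\le Cr^\alpha|h-h'|^\alpha .
\end{equation}

{\bf Step 1.} Let $\lambda=r^{-\nu/2}$, $u=R_\lambda b$ and $\theta^j=Z^j+\delta_{Z^j}u(X)$. By \eqref{res1}, $|\theta-Z|\le Cr^{8\zeta}|Z|$. If $r_0$ is small, all the terms considered below vanish unless $Z\in S$. So in the estimates we assume $|Z|\le2r$. By \eqref{zv},
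$$
d\theta^j=\lambda\,\delta_{Z^j}u(X)\,dt+\delta_{Z^j}\nabla u(X)\,dW .
$$
The drift here is $O(r^{1-\nu/2})$. The resolvent identity gives $G-\nabla R^0_\lambda b=\lambda R^0_\lambda G$. By \eqref{res1}, this function has Lipschitz constant at most $C\lambda^{(1-\alpha)/2}\le Cr^{-\nu/12}$. Together with \eqref{res2}, this shows that for $|h|\le2r$
$$
|\delta_h\nabla u-\delta_hG|\le C\bigl(r^{\alpha+\nu/24}+r^{1-\nu/12}\bigr)\le Cr^{H+7\zeta}.
$$
By It\^o's formula, the drift of $\varphi(\theta)$ equals
\begin{equation}\label{drift}
\tfrac12\nabla^2\varphi(Z):a(X,Z)+O(r^{6\zeta-\nu}).
\end{equation}

{\bf Step 2.} Take a smooth partition of unity $\{\chi_i\}$ on $\R^{nd}$ with bounded overlap, such that $\chi_i$ is supported within distance $Cr^{1+\zeta}$ of a point $y_i$ and $|\nabla^j\chi_i|\le Cr^{-j(1+\zeta)}$ for $j\le 2$. Put
$$
f_i=\tfrac12\nabla^2\varphi(y_i):\bigl[a(\cdot,y_i)-P_ra(\cdot,y_i)\bigr].
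$$
If $\chi_i(\theta)\ne0$, then $|y_i-Z|\le Cr^{1+\zeta}$. By \eqref{abound} and \eqref{type}, the expression \eqref{drift} equals
$$
\kappa\cA\varphi(Z)+\sum_i\chi_i(\theta)f_i(X)+O(r^{\eta-\nu}),\qquad\eta=\min(\zeta/3,\eta_0).
$$

{\bf Step 3.} It remains to remove the sum. Since $\|g-P_rg\|_{\alpha-1}\le Cr^{(1-\alpha)/2}\|g\|_\infty$, we have $\|f_i\|_{\alpha-1}\le Cr^{2\alpha-2+(1-\alpha)/2}$. Let $\mu=r^{-\nu}$ and $v_i=R_\mu f_i$. By \eqref{res1} and the inequality $1-\nu>1/3$,
$$
\|v_i\|_\infty+r^{\nu/2}\|\nabla v_i\|_\infty\le Cr^{(1-\alpha)(1-\nu)/2-2(H-\alpha)}\le Cr^{16\zeta}.
$$
By \eqref{ito}, the drift of $\chi_i(\theta)v_i(X)$ is $-\chi_i(\theta)f_i(X)$ plus three terms:
\begin{enumerate}[{1.}]
\item $\mu\chi_i(\theta)v_i(X)=O(r^{16\zeta-\nu})$;
\item $v_i(X)$ times the drift of $\chi_i(\theta)$, which is $O\bigl(r^{16\zeta}(r^{-\zeta-\nu/2}+r^{2\alpha-2-2\zeta})\bigr)$;
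\item the covariation term, which is $O(r^{\alpha-1-\zeta}\,r^{16\zeta-\nu/2})$.
\end{enumerate}
Each of them is $O(r^{13\zeta-\nu})$. Thus the proposition holds with
$$\xi=\varphi(\theta)-\varphi(Z)+\sum_i\chi_i(\theta)v_i(X).\qedhere$$
\end{proof}

In the next three statements $Z$ is the difference of two weak solutions.

\begin{corollary}\label{cor:avg}
After decreasing $r_0$, the following holds. Let $0<\delta\le r_0$, $\gamma>0$ and $\langle h\rangle=\max(\delta,|h|)$. Let $F\in C^3(\R^d)$ satisfy $|\nabla^jF(h)|\le\langle h\rangle^{\gamma-j}$ for $0\le j\le3$. If $\sigma$ is a bounded stopping time and $|Z|\le r_0$ on $[0,\sigma]$, then
\begin{multline*}
\Bigl|\E F(Z_\sigma)-F(Z_0)-\kappa\,\E\int_0^\sigma\cA F(Z_t)\,dt\Bigr|\\
\le C_\gamma\,\E\Bigl[\langle Z_0\rangle^{\gamma+\eta}+\langle Z_\sigma\rangle^{\gamma+\eta}+\int_0^\sigma\langle Z_t\rangle^{\gamma+\eta-\nu}dt\Bigr],
\end{multline*}
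where $C_\gamma$ does not depend on $\delta$.
\end{corollary}

\begin{proof}
Split $F$ by a dyadic partition of unity into pieces supported in $\{|h|\le2\delta\}$ and in $\{2^{k-1}\delta\le|h|\le2^{k+1}\delta\}$, $k\ge1$. Apply Proposition \ref{pr:avg} with $r=2^{k+1}\delta$, $k\geq 0$, to the finitely many pieces that matter, each divided by a multiple of $r^\gamma$. The sets $S$ have bounded overlap, and on each of them $\langle h\rangle$ is comparable to $r$.
\end{proof}

The natural time scale at distance $r$ is
$$\tau_r=r^\nu/\kappa .$$
It is essential that the constants $c$ and $L$ in the next lemma do not depend on $H$ or $b$.

\begin{lemma}\label{le:two}
For each $\eps_0>0$ there is $c=c(\eps_0,d,p)>0$ such that, for every $b$ of type $(H,\wp)$, the following holds with some $\bar r>0$. Let $r\le\bar r$ and $|Z_0|\le2r$. Put $\sigma=\inf\{t:|Z_t|\ge4\bar r\}$ and $z_t=Z_{(t\tau_r)\wedge\sigma}/r$.
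\begin{enumerate}[{1.}]
\item $\E(1+|z_t|^2)^{p/2}\le Le^{Lt}$.
\item $\|z_t-z_0\|_{L^p}\le\eps_0$ for $t\le c$.
\item If $f\in C^3(\R^d)$ and $|\nabla^jf(z)|\le C_f(1+|z|)^{2-j}$ for $0\le j\le3$, then
$$
\E f(z_t)-f(z_0)-\int_0^t\E\,\cA f(z_s)\,ds\to0\quad\text{as }r\to0,
$$
uniformly in the pair of solutions and locally uniformly in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Corollary \ref{cor:avg} with $\delta=r$ and $4\bar r\le r_0$. Take first $F=(r^2+|h|^2)^{p/2}$ and $\gamma=p$. Since $|D(h)|\le L|h|^{2-\nu}$, we have $\kappa\tau_r|\cA F|\le LF$. Hence $m(t)=\E(1+|z_t|^2)^{p/2}$ satisfies
$$
m(t)\le m(0)+L\int_0^tm(s)\,ds+\eps_1\Bigl(m(0)+m(t)+\int_0^tm(s)\,ds\Bigr),
$$
where $\eps_1=C\bar r^{\,\eta}$ is as small as we wish. Gronwall's lemma gives assertion 1. The choice $F=|h-Z_0|^p$ now gives $\E|z_t-z_0|^p\le L(t+\eps_1)$ for $t\le1$, which implies assertion 2.

For assertion 3 take $F(h)=r^2f(h/r)$ and $\gamma=2$. By assertion 1, the error in Corollary \ref{cor:avg}, divided by $r^2$, is $O(r^\eta)$. The part of the integral after the stopping time also tends to zero by assertion 1, because there $|z_s|=4\bar r/r$.
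\end{proof}

\begin{lemma}\label{le:strong}
Let $4H^2\wp>d$. Then \eqref{main} has a pathwise unique strong solution from every point. Two solutions meet before time $1$ with probability at least $1-C|Z_0|^\nu$.
\end{lemma}

\begin{proof}
For $\gamma\in[\nu,\gamma_0)$ take a smooth function $F_1$ equal to $|h|^\gamma$ for $|h|\ge1$, and put $F(h)=\delta^\gamma F_1(h/\delta)$. By \eqref{power}, $\kappa\cA F=-c|h|^{\gamma-\nu}$ for $|h|\ge\delta$, with $c>0$. For $|h|\le\delta$ we have $|\cA F|\le C\delta^{\gamma-\nu}$. Fix a small $r>0$.

Let $\gamma>\nu$ and $Z_0=0$. Let $\sigma$ be the minimum of $t$ and the first time when $|Z|=r$. Letting $\delta\to0$ in Corollary \ref{cor:avg}, we obtain
$$
(1-Cr^\eta)\,\E|Z_\sigma|^\gamma+(c-Cr^\eta)\,\E\int_0^\sigma|Z_s|^{\gamma-\nu}ds\le0 .
$$
Hence $Z=0$, and the Yamada--Watanabe theorem applies.

Now let $\gamma=\nu$ and $\delta<|Z_0|<r$. Let $\sigma$ be the minimum of $t$ and the exit time of $|Z|$ from $(\delta,r)$. Corollary \ref{cor:avg} gives $\E|Z_\sigma|^\nu+c\,\E\sigma\le4|Z_0|^\nu$. It remains to let $t\to\infty$ and $\delta\to0$, and to apply Chebyshev's inequality.
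\end{proof}

\section{Main results}

We start with the line, where the funnel can be enclosed between two adapted solutions.

\begin{theorem}\label{th:line}
Let $d=1$, $b\in\cC^{-s}$ with $s<1/3$, and $x\in\R$. Then for almost every Brownian path the equation \eqref{main} has exactly one path solution on each interval $[0,T]$.
\end{theorem}

\begin{proof}
Let $0<\eps\le1$, and let $X^\pm$ be weak solutions from $x$ for the drifts $b\pm\eps$. Let $Y$ be a path solution for $b$ from $x$. If $X^+_t=Y_t$ at some time, then \eqref{young} gives $X^+_{t+h}-Y_{t+h}=\eps h+O(h^{19/18})>0$ for small $h>0$. Hence $Y\le X^+$, and similarly $X^-\le Y$.

Fix a large $\lambda$, and put $u=R_\lambda b$ and $\Phi=\mathrm{id}+u$. For the drift $b\pm\eps$, the function $u$ solves the resolvent equation with right-hand side $(b\pm\eps)\mp\eps\Phi'$. By Lemma \ref{le:ito},
$$
d\Phi(X^\pm)=(\lambda u\pm\eps\Phi')(X^\pm)\,dt+\Phi'(X^\pm)\,dW .
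$$
Since $1/2\le\Phi'\le3/2$ and $X^-\le X^+$, Gronwall's lemma gives $\E(X_t^+-X_t^-)\le C_t\eps$. Therefore $\E\diam\cK_t(x)=0$ for every $t$. Existence follows from Lemma \ref{le:path}.
\end{proof}

In higher dimensions there is no comparison principle. The next proposition replaces it by transferring a bound for pairs of adapted solutions to the whole funnel. Given $\bar r>0$, put
$$
V_t(K)=\min\bigl(\bar r,\ \diam\cK_t(K)\bigr).
$$

\begin{proposition}\label{pr:funnel}
There is $\eps_0=\eps_0(d,p)>0$ with the following property. Suppose that $\bar r,k>0$ and that the difference $Z$ of any two weak solutions satisfies
\begin{equation}\label{hyp}
\bigl\|\min(\bar r,|Z_t-Z_0|)\bigr\|_{L^p}\le\eps_0r\quad\text{whenever }|Z_0|\le r\le\bar r,\ t\le kr^\nu .
\end{equation}
Then for all $t,r>0$ and every compact set $K$ with $\diam K\le r$,
\begin{equation}\label{disp}
\|V_t(K)\|_{L^p}\le3^{1+t/(kr^\nu)}\,r .
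\end{equation}
\end{proposition}

\begin{proof}
Let $\cP(t,\rho,B)$ be the following statement:
$$
\|\max(r,V_t(K))\|_{L^p}\le Br\quad\text{whenever }r\ge\rho\text{ and }\diam K\le r .
$$

{\bf Step 1.} \emph{$\cP(t,\rho,B)$ implies $\cP(nt,\rho,B^n)$.} Put $r_i=\max(r,V_{it}(K))$. If $r_i\ge\bar r$, then $r_{i+1}\le r_i$. Otherwise $\diam\cK_{it}(K)\le r_i$. In both cases, \eqref{semi} and the Markov property give $\E[r_{i+1}^p\mid\mathcal F_{it}]\le B^pr_i^p$.

{\bf Step 2.} \emph{There is an integer $N=N(d,p)$ such that, if $t\le k\rho^\nu$, then $\cP(t,\rho,3)$ implies $\cP(Nt,N^{1.02}\rho,3)$.}

Let $\diam K\le r$ with $r\ge\rho$. We may assume $r\le\bar r$, since otherwise $\max(r,V_t(K))=r$. Let $J\ge0$ be the least integer with $2^{-J}r\le\rho$. For $0\le j\le J$ choose a $2^{-j}r$-net $\Gamma_j\subset K$ with at most $L2^{jd}$ points, where $\Gamma_0=\{x\}$. Take weak solutions $X^y$ from all these points, and put $U(y)=X^y_t-y$.

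Each point of $\Gamma_j$, $1\le j\le J$, is within distance $2^{1-j}r$ of a point of $\Gamma_{j-1}$. Since $2^{1-j}r>\rho$, the hypothesis \eqref{hyp} applies to these pairs. By chaining,
$$
\Bigl\|\max_{y\in\Gamma_J}\min\bigl(\bar r,|U(y)-U(x)|\bigr)\Bigr\|_{L^p}\le L\sum_{j=1}^J2^{jd/p}\,\eps_0\,2^{-j}r\le L\eps_0r .
$$
Every path solution from $K$ starts in a closed ball $B(y,\rho)$ with $y\in\Gamma_J$, and $X^y_t$ belongs to the funnel of this ball. Consequently,
$$
V_t(K)\le r+2\max_{y\in\Gamma_J}\min\bigl(\bar r,|U(y)-U(x)|\bigr)+2\max_{y\in\Gamma_J}V_t\bigl(B(y,\rho)\bigr).
$$
By $\cP(t,\rho,3)$, the last maximum has $L^p$-norm at most $L(r/\rho)^{d/p}\rho$. Since $d/p\le0.01$,
$$
\|\max(r,V_t(K))\|_{L^p}\le r\bigl(1+L\eps_0+L(\rho/r)^{0.99}\bigr).
$$
As $0.99\cdot1.02>1$, we can choose $N\ge2$ with $LN^{-0.99\cdot1.02}\le1/(2N)$. Then put $\eps_0=1/(2LN)$. We obtain $\cP(t,N^{1.02}\rho,1+1/N)$, and it remains to apply Step 1.

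{\bf Step 3.} \emph{$\cP(t,t^{1.05},3)$ holds for all sufficiently small $t$.} Indeed, if $t\le1$ and $\diam K\le r$, then \eqref{young} gives
$$
\diam\cK_t(K)\le r+\Xi_1t^{1/2}r^{2/3}+C(1+\Xi_1)^3t^{19/18}.
$$
For $r\ge t^{1.05}$ the right-hand side is at most $r\bigl(1+C(1+\Xi_1)^3t^{1/180}\bigr)$.

{\bf Step 4.} Let $0<t\le kr^\nu$. Put $t_n=N^{-n}t$ and $\rho_n=N^{-1.02n}r$. Then $t_n\le k\rho_n^\nu$ for all $n$, because $1.02\,\nu<1$. For large $n$ we also have $\rho_n\ge t_n^{1.05}$, so $\cP(t_n,\rho_n,3)$ holds by Step 3. Applying Step 2 $n$ times, we obtain $\cP(t,r,3)$. For general $t$, the estimate \eqref{disp} follows from Step 1.
\end{proof}

\begin{theorem}\label{th:all}
Let $d\ge1$ and $b\in\cC^{-s}$ with $0<s<1/3$. For every $m<\infty$ there is $C$ such that, for all $x$ and $t$,
$$
\bigl\|\min\bigl(1,\diam\cK_t(x)\bigr)\bigr\|_{L^m}\le C\,t^{1/(2s)} .
$$
\end{theorem}

\begin{proof}
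Take $H=1-s$ and $p\ge m$. We verify \eqref{hyp} with $\bar r=1$. Given $\eps_1\in(0,1/2)$, fix $\lambda$ so large that $u=R_\lambda b$ satisfies $\|\nabla u\|_\infty\le\eps_1$. For weak solutions $X$ and $Y$, put $Z=Y-X$ and $\theta=Z+u(Y)-u(X)$. Then $|\theta-Z|\le\eps_1|Z|$. By \eqref{zv}, $\theta$ has drift $O(|\theta|)$ and diffusion coefficient $O(|\theta|^H)$.

Let $|Z_0|\le r\le1$. It\^o's formula gives $\E(r^2+|\theta_t|^2)^{p/2}\le Lr^pe^{Ct/r^\nu}$. If $k$ is small and $t\le kr^\nu$, the Burkholder--Davis--Gundy inequality yields
$$\|Z_t-Z_0\|_{L^p}\le(L\eps_1+C\sqrt k)\,r.$$
Choosing first $\eps_1$ and then $k$, we obtain \eqref{hyp}. Now apply \eqref{disp} with $r=t^{1/\nu}$.
\end{proof}

From now on $d\ge2$ and $b$ is of type $(H,\wp)$. We use Lemma \ref{le:two} with the constant $\eps_0$ of Proposition \ref{pr:funnel}, and take $\bar r$ from that lemma. Its assertion 2 gives \eqref{hyp} with $k=c/\kappa$. Hence
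\begin{equation}\label{disp2}
\|V_t(K)\|_{L^p}\le3^{1+t/(c\tau_r)}\,r\quad\text{if }\diam K\le r,
\end{equation}
where $c$ depends only on $d$. The next two lemmas decide whether a small funnel shrinks or grows.

\begin{lemma}\label{le:contract}
Let $4\wp>d$ and $\gamma=(4\wp-d)/(2+4\wp)$. There are $T>0$ and $H_2<1$, depending only on $d$ and $\wp$, with the following property. If $H>H_2$, then for all sufficiently small $r$ and all compact sets $K$ with $\diam K\le r$,
$$
\E\,V_{T\tau_r}(K)^\gamma\le\tfrac12r^\gamma .
$$
\end{lemma}

\begin{proof}
In this proof $o(1)$ denotes a quantity for which
$$\lim_{H\to1}\ \sup_b\ \limsup_{r\to0}\ \sup|o(1)|=0.$$
The inner supremum is over the sets $K$, the solutions and the times in $[0,T]$. The number $T$, the test functions and the nets below are kept fixed in these limits.

Let $\cA_1$ be the operator $\cA$ for $H=1$. The matrix $D(z)$ depends on $H$ continuously, locally uniformly in $z$, and $|D(z)|\le L(1+|z|^2)$. So Lemma \ref{le:two} gives, for the functions $f$ allowed there,
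\begin{equation}\label{lin}
\E f(z_t)=f(z_0)+\int_0^t\E\,\cA_1f(z_s)\,ds+o(1).
\end{equation}

We apply this twice. Since $\cA_1|z|^2=|z|^2$,
\begin{equation}\label{second}
\E|z_T|^2=e^T|z_0|^2+o(1).
\end{equation}
Next, $\gamma\in(0,1)$ is one half of the value of $\gamma_0$ at $H=1$. By \eqref{power}, $\cA_1|z|^\gamma=-2c_1|z|^\gamma$ with $c_1=c_1(d,\wp)>0$. For $f=(\beta^2+|z|^2)^{\gamma/2}$ we then have $\cA_1f\le-c_1f+c_2\beta^\gamma$, with $c_2=c_2(d,\wp)$. Indeed, for $\beta=1$ this holds because $\cA_1f/f\to-2c_1$ at infinity, and the general case follows by scaling. We use \eqref{lin} and then let $\beta\to0$. The result is
\begin{equation}\label{decay}
\E|z_T|^\gamma\le e^{-c_1T}+o(1)\quad\text{if }|z_0|=1 .
\end{equation}
Fix $T$ with $2d\,e^{-c_1T}\le1/4$.

Now let $0<\beta<1$, and let $\Gamma$ be a $\beta$-net of the closed unit ball. We choose it with at most $L\beta^{-d}$ points, among them $0$ and the basis vectors $e_1,\dots,e_d$. Pick $x\in K$, and take weak solutions $X^a$ from the points $x+ra$, $a\in\Gamma$. Put $v(a)=(X^a_{T\tau_r}-X^0_{T\tau_r})/r$. Let $\Omega'$ be the event that no two of these solutions reach distance $4\bar r$ by time $T\tau_r$. By assertion 1 of Lemma \ref{le:two}, $P(\Omega')=1-o(1)$. The same moment bound and \eqref{second} give
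$$
\E\bigl[|v(a)-v(a')|^21_{\Omega'}\bigr]=e^T|a-a'|^2+o(1),\qquad a,a'\in\Gamma .
$$
By polarization, $\E[v(a)\cdot v(a')1_{\Omega'}]=e^Ta\cdot a'+o(1)$. Expanding the square, we conclude that $v$ is almost linear:
\begin{equation}\label{almost}
\E\Bigl[\Bigl|v(a)-\sum_{j=1}^da_jv(e_j)\Bigr|^21_{\Omega'}\Bigr]=o(1),\qquad a\in\Gamma .
\end{equation}

The balls $B(x+ra,\beta r)$ cover $K$, and therefore
$$
\frac{V_{T\tau_r}(K)}r\le2\max_{a\in\Gamma}|v(a)|+\frac2r\max_{a\in\Gamma}V_{T\tau_r}\bigl(B(x+ra,\beta r)\bigr).
$$
For $H$ close to $1$ we have $\tau_{2\beta r}=(2\beta)^\nu\tau_r\ge\tau_r/2$. By \eqref{disp2}, the last term then has $L^p$-norm at most $L\,3^{2T/c}\beta^{0.99}$. Also by \eqref{disp2}, the complement of $\Omega'$ contributes $o(1)$ to $\E(V_{T\tau_r}(K)/r)^\gamma$. Using \eqref{almost} and \eqref{decay} on $\Omega'$, we obtain
$$
\E\bigl(V_{T\tau_r}(K)/r\bigr)^\gamma\le2d\,e^{-c_1T}+\bigl(L\,3^{2T/c}\beta^{0.99}\bigr)^\gamma+o(1).
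$$
It remains to choose $\beta$ so that the second term is at most $1/8$.
\end{proof}

\begin{lemma}\label{le:expand}
Let $\bar H\in(2/3,1)$ and $4\bar H^2\wp\le d$. There are $c_*,M>0$ and a neighbourhood of $\bar H$, depending only on $d,\wp,\bar H$, with the following property. If $H$ lies in this neighbourhood, then every connected compact set $K$ of sufficiently small diameter $r>0$ satisfies
$$
\E\min\bigl(Mr,\diam\cK_{\tau_r}(K)\bigr)^\nu\ge(1+c_*)\,r^\nu .
$$
\end{lemma}

\begin{proof}
Here $o(1)$ refers to the limit $r\to0$ with $b$ fixed, and is uniform in $K$. Choose $x_0,x_1\in K$ at distance $r$. Since $K$ is connected, there is $x_2\in K$ with $|x_2-x_0|=r/2$. Take weak solutions $X^j$ from these points, and put
$$
y_t=(y^1_t,y^2_t),\qquad y^j_t=(X^j_{t\tau_r}-X^0_{t\tau_r})/r .
$$
Then $y_0$ lies in the compact set $\Sigma=\{|y^1|=1,\ |y^2|=1/2\}$. Let $\Lambda=\{0<|y^1|<1,\ 2<|y^2|<3\}$. For $M\ge3$,
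\begin{equation}\label{split}
\min\bigl(M,r^{-1}\diam\cK_{\tau_r}(K)\bigr)^\nu\ge\min(M,|y^1_1|)^\nu+(2^\nu-1)\,1_\Lambda(y_1).
\end{equation}

{\bf Step 1.} We bound $P(y_1\in\Lambda)$ from below. Since $d\ge2$, the open set
$$U=\{y^1\ne0,\ y^2\ne0,\ y^1\ne y^2\}\subset\R^{2d}$$
is connected. The operator $\cA$ with $n=2$ has smooth coefficients in $U$, and it is elliptic there. Indeed, by \eqref{spec} a null vector $(\xi_1,\xi_2)$ satisfies
$$Q(k)\sum_{j=1}^2\xi_j(e^{ik\cdot y^j}-1)=0\quad\text{for all }k\neq 0.$$
Thus either the scalar product or the exterior product of this sum with $k$ vanishes identically. Distinct exponentials are linearly independent over the polynomials, so $\xi_1=\xi_2=0$.

Choose a bounded connected smooth domain $O$, with closure in $U$, which contains $\Sigma$ and meets $\Lambda$. Choose a nonzero $g\in C_0^\infty(O\cap\Lambda)$ with $0\le g\le1$. For $H=\bar H$, let $q$ solve $(\partial_t+\cA)q=0$ in $[0,1)\times O$, with zero lateral values and $q(1,\cdot)=g$. By the strong maximum principle, $\min_\Sigma q(0,\cdot)>0$. Take a smooth convex function $\phi$ on $[0,\infty)$ which vanishes near zero, satisfies $0\le\phi(t)\le t$, and is positive at this minimum. Then $\varphi=\phi(q)$, extended by zero, is smooth and compactly supported. It satisfies
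$$
(\partial_t+\cA)\varphi\ge0,\qquad\varphi(1,\cdot)\le1_\Lambda,\qquad\varphi(0,\cdot)\ge2c_3\ \text{ on }\Sigma,
$$
for some $c_3>0$. For $H$ close to $\bar H$ we still have $(\partial_t+\cA)\varphi\ge-c_3$.

Split $[0,1]$ into $m$ equal intervals, freeze the time variable of $\varphi$ on each of them, and apply Proposition \ref{pr:avg} after rescaling. Letting first $r\to0$ and then $m\to\infty$, we obtain
$$
\E\varphi(1,y_1)=\varphi(0,y_0)+\int_0^1\E(\partial_t+\cA)\varphi(t,y_t)\,dt+o(1).
$$
Hence $P(y_1\in\Lambda)\ge c_3-o(1)$.

{\bf Step 2.} We estimate the first term in \eqref{split}. For $f=(\beta^2+|z|^2)^{\nu/2}$,
$$
\cA f=\frac\nu2\Bigl(\frac{|z|^2}{\beta^2+|z|^2}\Bigr)^{1-\nu/2}\Bigl(1-\frac{(2-\nu)\ell|z|^2}{\beta^2+|z|^2}\Bigr)\ge-(\gamma_0-\nu)_+ .
$$
Let $z$ be the stopped process of Lemma \ref{le:two} for the pair $X^0,X^1$. By assertion 3 of that lemma,
$$\E|z_1|^\nu\ge1-\beta^\nu-(\gamma_0-\nu)_+-o(1).$$
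By assertion 1, $\E[|z_1|^\nu1_{\{|z_1|>M\}}]\le L/M$. If $Mr<4\bar r$, then $z_1=y^1_1$ on the event $\{|z_1|\le M\}$. Thus the expectation of the right-hand side of \eqref{split} is at least
$$
1+(2^\nu-1)c_3-\beta^\nu-L/M-(\gamma_0-\nu)_+-o(1).
$$
The quantity $(\gamma_0-\nu)_+$ is continuous in $H$ and vanishes at $\bar H$. It remains to take $\beta$ small, $M$ large and $H$ close to $\bar H$.
\end{proof}

We are now ready to prove Theorem \ref{th:main}. By Lemma \ref{le:gauss}, it suffices to consider a fixed drift of type $(H,\wp)$.

\begin{proof}[Proof of assertion 1]
Take $\gamma,T,H_2$ from Lemma \ref{le:contract}. Increase $H_2$ so that $H>H_2$ implies $\nu<\gamma$ and $H>H_0$. Path solutions exist by Lemma \ref{le:path}.

Fix $t>0$. Let $\eps<\bar r$ be so small that Lemma \ref{le:contract} applies to all $r\le\eps$, and let $0<\delta<\eps$. Define stopping times by $t_0=0$ and
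$$
\rho_i=\max\bigl(\delta,V_{t_i}(\{x\})\bigr),\qquad t_{i+1}=t_i+T\tau_{\rho_i}.
$$
Let $\Omega_i=\{\rho_j\le\eps\text{ for all }j<i\}$ and $m_i=\E[\rho_i^\gamma1_{\Omega_i}]$. By \eqref{semi}, the strong Markov property and Lemma \ref{le:contract},
$$m_{i+1}\le\delta^\gamma+m_i/2.$$
Since $m_0=\delta^\gamma$, we have $m_i\le2\delta^\gamma$ for all $i$. For $n=\lceil t/(T\tau_\delta)\rceil$ it follows that
$$
1-P(\Omega_{n+1})\le2n(\delta/\eps)^\gamma\le C_{t,\eps}\,\delta^{\gamma-\nu}.
$$
The right-hand side tends to zero as $\delta\to0$. On $\Omega_{n+1}$ we have $t_n\ge t$, the gaps $t_{i+1}-t_i$ are at most $T\tau_\eps$, and $\diam\cK_{t_i}(x)\le\eps$ for $i\le n$.

Thus, almost surely, $[0,t]$ contains a $T\tau_\eps$-dense set of times at which any two path solutions from $x$ differ by at most $\eps$. Let $\eps\to0$ along a sequence. Since path solutions are continuous, they all coincide.

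To prove the claim about the exceptional set, consider the drift $-b$ and the Brownian motion $\widetilde W_t=W_{1-t}-W_1$, $t\le1$. Apply Lemma \ref{le:strong} to pairs of initial points whose distance tends to zero. Almost surely there are two path solutions for $(-b,\widetilde W)$ which start from different points and coincide at time $1$. Reversing time, we obtain two different path solutions for $(b,W)$ with the same initial point.
\end{proof}

\begin{proof}[Proof of assertions 2 and 3]
The statement about strong solutions is contained in Lemma \ref{le:strong}. The conclusion of Lemma \ref{le:expand} holds whenever $4H^2\wp\le d$, as we see by taking $\bar H=H$. If $4\wp>d$, then $H_0\in(2/3,1)$. Taking $\bar H=H_0$, we see that it also holds on some interval $(H_0,H_1)$. We shall deduce from this conclusion that, for all small $r$ and all $t>0$,
\begin{equation}\label{lower}
P\Bigl(\sup_{s\le t}\diam\cK_s(x)\ge r\Bigr)\ge1-Cr^\nu/t .
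\end{equation}

Let $0<\delta<r$. We construct stopping times $t_i$ and connected compact sets $K_i$ with diameters $\rho_i\ge\delta$. Put $t_0=0$ and $K_0=B(x,\delta/2)$. Given $t_i$ and $K_i$, put
$$
t_{i+1}=t_i+\tau_{\rho_i},\qquad K'=\cK_{\tau_{\rho_i}}\bigl(K_i;W_{t_i+\cdot}-W_{t_i}\bigr).
$$
The set $K'$ is connected by Lemma \ref{le:path}. If $\diam K'\ge\delta$, let $K_{i+1}=K'$. Otherwise let $K_{i+1}$ be the closed ball of diameter $\delta$ centred at a measurably chosen point of $\cK_{t_{i+1}}(x)$. In both cases $\rho_{i+1}\ge\diam K'$.

Let $n$ be the first index with $\rho_n\ge r$. On the event $\{i<n\}$, Lemma \ref{le:expand} gives
$$
\E\bigl[\min(Mr,\rho_{i+1})^\nu\mid\mathcal F_{t_i}\bigr]\ge\rho_i^\nu+c_*\kappa\,(t_{i+1}-t_i).
$$
Summing over $i$, and noting that each step lasts at least $\tau_\delta$, we find that $n$ is finite and $c_*\kappa\,\E t_n\le(Mr)^\nu$. Hence $P(t_n\le t)\ge1-Cr^\nu/t$, with $C$ independent of $\delta$. By Fatou's lemma, with at least this probability the event $\{t_n\le t\}$ occurs for infinitely many $\delta=1/m$.

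Fix a good path for which this happens. Consider the last time a ball was inserted in the construction. It shows that each point of $K_n$ is reached at time $t_n$ by a curve from $x$ made of two path solutions, separated by a single jump of size at most $\delta$. Choose two such curves which are at distance at least $r$ at time $t_n$, and continue them as path solutions up to time $t$. By \eqref{young}, we can pass to a subsequence $\delta\to0$ along which $t_n$ and the jump times converge and the curves converge uniformly. By Lemma \ref{le:path}, each limit is a path solution on either side of its limiting jump time. It is continuous and obeys the H\"older bound in \eqref{young} up to that time, so it is a path solution on $[0,t]$. The two limits start from $x$ and are at distance at least $r$ at some time $s\le t$. This proves \eqref{lower}.

Letting $r\to0$, we see that almost surely there are at least two path solutions from $x$ on every interval $[0,t]$. The set of these solutions is connected, so it has the cardinality of the continuum.
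\end{proof}

Note finally that in the setting of assertions 2 and 3 both \eqref{disp2} and \eqref{lower} apply. Thus the funnel opens at the rate $t^{1/(2-2H)}$ of Theorem \ref{th:all}, even when $H_0<H<H_1$ and there is only one adapted solution.

\end{document}
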